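\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Exceptional Bianchi cosmologies]
{The initial singularity of every exceptional vacuum Bianchi cosmology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The exceptional Bianchi VI$_{-1/9}$ cosmologies are governed by a polynomial differential system with several invariant algebraic hypersurfaces. We use their cofactors to build monotone functions, and with them we classify the behaviour at the initial singularity of every vacuum solution. The same is done for orthogonal perfect fluids with $0<\gamma<10/9$, which include dust. Either the solution converges to an equilibrium from an explicit list, or it oscillates and tends to the set of vacuum states of Bianchi types I and II. The first alternative occurs only on countably many submanifolds of positive codimension. This proves the attractor conjecture for these models in the form that Ringstr\"om's theorem has for type IX. We also show that the smaller attractor proposed by Hewitt, Horwood and Wainwright fails to attract a set of oscillating vacuum solutions of dimension at least three.
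\end{abstract}

\maketitle

\section{Introduction}

According to Belinskii, Khalatnikov and Lifshitz \cite{BKL}, a typical cosmological singularity is approached through an endless sequence of Kasner states. The first test of this picture is given by spatially homogeneous solutions, for which Einstein's equations become a polynomial differential system, see the book \cite{WE}. Three families have the maximal number of parameters: the Bianchi types VIII and IX, and the exceptional type VI$_{-1/9}$.

For the first two families much is known. Ringstr\"om \cite{R1,R2} proved that, apart from explicit exceptions, their vacuum solutions oscillate and have unbounded curvature, and that the solutions of type IX converge to the set of vacuum states of types I and II; see also \cite{HU}. Brehm \cite{Br} extended the convergence to generic vacuum solutions of type VIII. Solutions that follow prescribed chains of Kasner states were constructed in \cite{Be,BD,LHWG}.

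The third family has resisted these methods. In the Hubble-normalized variables of Hewitt, Horwood and Wainwright \cite[Sec.~2]{HHW}, and for an orthogonal perfect fluid whose pressure is $\gamma-1$ times its density, the equations are
\begin{equation}\label{eq:hhw}
\begin{cases}
\Sigma_+'=(q-2)\Sigma_++3\Sigma_2^2-2N_-^2-6A^2,\\
\Sigma_-'=(q-2)\Sigma_--\sqrt3\,\Sigma_2^2+2\sqrt3\,(\Sigma_\times^2-N_-^2+A^2),\\
\Sigma_2'=(q-2-3\Sigma_++\sqrt3\,\Sigma_-)\Sigma_2,\\
\Sigma_\times'=(q-2-2\sqrt3\,\Sigma_-)\Sigma_\times-8N_-A,\\
N_-'=(q+2\Sigma_++2\sqrt3\,\Sigma_-)N_-+6\Sigma_\times A,\\
A'=(q+2\Sigma_+)A,
\end{cases}
\end{equation}
where $\Sigma^2=\Sigma_+^2+\Sigma_-^2+\Sigma_2^2+\Sigma_\times^2$ and
\[
\Omega=1-\Sigma^2-N_-^2-4A^2,\qquad q=2\Sigma^2+\tfrac12(3\gamma-2)\Omega .
\]
The state space $\mathcal D$ is the compact invariant set where $A,\Sigma_2,\Omega\ge0$ and $(\Sigma_++\sqrt3\,\Sigma_-)A=\Sigma_\times N_-$. It has dimension five, and its vacuum part $\Omega=0$ has dimension four. A solution is \emph{exceptional} if $A>0$ and $\Sigma_2>0$. The singularity corresponds to $\tau\to-\infty$, where $\tau$ is the time variable. Unless otherwise stated, all limits are taken in this direction.

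We will meet the following vacuum equilibria.
\begin{itemize}
\item The Robinson--Trautman point $RT$:
\[
\Sigma_+=-\tfrac13,\quad \Sigma_-=\tfrac1{3\sqrt3},\quad \Sigma_2^2=\tfrac5{27},\quad A^2=\tfrac16,\quad \Sigma_\times=N_-=0.
\]
\item The plane wave points: $0<A\le1/4$, $\Sigma_2=0$ and
\[
\Sigma_+=A-1,\quad \Sigma_-=\sqrt3A,\quad \Sigma_\times=-N_-,\quad N_-^2=A(1-4A).
\]
\item The Kasner points, where $\Sigma_+^2+\Sigma_-^2=1$. Three of them are flat. We write $K_*$ for the non-flat one with $(\Sigma_+,\Sigma_-)=(-\sqrt3/2,1/2)$.
\end{itemize}
The vacuum states of types I and II, written in possibly rotating frames, form the set
\[
\mathcal A=\{A=\Omega=\Sigma_\times N_-=0\}.
\]
The \emph{attractor conjecture} asserts that generic exceptional solutions tend to $\mathcal A$ and oscillate. It originates in \cite{HHW} and was formulated for vacuum by Lappicy and Uggla \cite{LU}, who solved the equations on $\mathcal A$. They point out that no theorem on oscillatory singularities was available for this model, which lacks the Hamiltonian structure that produces monotone functions for types VIII and IX. Rigorous results had been obtained for the subfamily $\Sigma_\times=N_-=0$ in \cite{He}, for the non-exceptional models in \cite{HW,Ra}, and for stiff fluids in \cite{OG}. None of these cases is oscillatory.

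Our first result describes every solution, with no genericity assumption.

\begin{theorem}\label{th:main}
Consider an exceptional solution of \eqref{eq:hhw}, either in vacuum or with $0<\gamma<10/9$. Then $\Omega\to0$ exponentially, and exactly one of the following holds.
\begin{enumerate}[(a)]
\item The solution converges to $RT$.
\item It converges to a plane wave point.
\item It converges to $K_*$.
\item Its $\alpha$-limit set is contained in $\mathcal A$, and contains an orbit of type II and at least two Kasner points, one of them non-flat. In particular $A\to0$, $\Sigma_\times N_-\to0$ and
\[
\liminf|N_-|=0<\limsup|N_-|.
\]
\end{enumerate}
\end{theorem}

In vacuum $RT$ is a sink \cite{HHW}, so case (a) reduces to $RT$ itself. Our second result shows that (d) is the generic case, both in the sense of category and in the sense of measure.

\begin{theorem}\label{th:small}
In the vacuum state space, and in the non-vacuum one when $0<\gamma<10/9$, the solutions in cases (a), (b) and (c) lie in a countable union of $\mathcal C^1$ submanifolds of positive codimension.
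\end{theorem}

The two theorems together prove the attractor conjecture in vacuum and for dust. They also have the following consequence.

\begin{cor}\label{co:curv}
Under the hypotheses of Theorem \ref{th:main}, the Kretschmann scalar is unbounded as $\tau\to-\infty$ for every solution that converges neither to $RT$ nor to a plane wave point.
\end{cor}

It is natural to ask whether $\mathcal A$ can be replaced by a smaller set. Conjecture~5.1 of \cite{HHW} proposes the two-dimensional set
\[
\mathcal A_0=\mathcal A\cap\{\Sigma_2N_-=\Sigma_2\Sigma_\times=0\},
\]
on which a curvature transition and a rotation of the frame never take place at the same time. Our third result shows that this replacement makes Theorem \ref{th:main} false.

\begin{theorem}\label{th:gold}
There are exceptional vacuum solutions in case (d) with
\[
\limsup\,\Sigma_2|N_-|>0 .
\]
They fill a set of Hausdorff dimension at least three in the four-dimensional vacuum state space.
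\end{theorem}

These solutions follow the periodic Kasner sequence associated with the golden ratio. In the billiard description of \cite{DHN}, the corresponding closed trajectory passes through a corner of the table, and this is what suggests the result. To select them we use a shooting argument; stable sets of such cycles were constructed for types VIII and IX in \cite{LHWG}. Theorem \ref{th:gold} does not decide whether $\mathcal A_0$ attracts typical solutions. We also do not treat fluids with $\gamma\ge10/9$, except as in Remark \ref{re:gamma}.

Our method comes from planar systems. Gasull and Giacomini \cite{GG} exclude periodic orbits by multiplying powers of invariant algebraic curves by a polynomial, chosen so that the derivative of the product has a fixed sign. Monotone functions of a related form are classical for other Bianchi types \cite{HW,WE}. The obstacle in \eqref{eq:hhw} is that $\Sigma_\times=0$ and $N_-=0$ are not invariant. We remove it by a change of variables that eliminates the constraint and reveals new invariant hypersurfaces. This is done in Section \ref{se:pre}, where we also construct the monotone functions. The remaining sections prove the results in the order in which we have stated them.

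\section{Preliminary results}\label{se:pre}

For a polynomial differential system, $f=0$ is an \emph{invariant algebraic hypersurface} with \emph{cofactor} $k_f$ if $f'=k_ff$ for some polynomial $k_f$. Given several of them, real numbers $\alpha_i$ and a polynomial $g$, one has
\begin{equation}\label{eq:met}
\Big(g\prod|f_i|^{\alpha_i}\Big)'=\Big(g'+g\sum\alpha_ik_{f_i}\Big)\prod|f_i|^{\alpha_i}.
\end{equation}
The approach of \cite[Sec.~2]{GG} is to choose $g$ and the $\alpha_i$ so that the first factor on the right does not change sign.

We will use two elementary facts about functions on $(-\infty,0]$.
\begin{enumerate}
\item[(F1)] An integrable function with bounded derivative tends to $0$. If a function converges and has bounded second derivative, then its derivative tends to $0$.
\item[(F2)] If $f$ is positive and bounded and $f'/f\to\kappa$, then $\kappa\ge0$.
\end{enumerate}
The letters $c$ and $C$ denote positive constants.

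\subsection{New variables}
Write $w=\Sigma_\times$, $n=N_-$, $T=\Sigma_2^2$, $\rho=\frac32(2-\gamma)\in(0,3)$ and
\[
v=\tfrac14(3\Sigma_+-\sqrt3\,\Sigma_-),\qquad z=\tfrac12(\Sigma_++\sqrt3\,\Sigma_-).
\]
Then $\Sigma_+=v+z/2$ and $2-q=2n^2+8A^2+\rho\Omega$. The system becomes
\begin{equation}\label{eq:vz}
\begin{aligned}
v'&=(q-2)v+3T-\tfrac32w^2-6A^2,& z'&=(q-2)z+3w^2-4n^2,\\
w'&=(q-2+2v-3z)w-8nA,& n'&=(q+4z)n+6wA,\\
T'&=\big(2(q-2)-8v\big)T,& A'&=(q+2v+z)A,
\end{aligned}
\end{equation}
with
\[
wn=2zA,\qquad \tfrac43v^2+z^2+w^2+n^2+4A^2+T+\Omega=1 .
\]
The flat Kasner points are $(v,z)=(\pm3/4,-1/2)$ and $(0,1)$, and $K_*$ is $(v,z)=(-\sqrt3/2,0)$.

For $A>0$ put
\[
r=\sqrt{z^2+w^2+n^2+4A^2},\quad \xi=\frac{w}{\sqrt{w^2+4A^2}},\quad \eta=\frac{n}{\sqrt{n^2+4A^2}},
\]
and $x=1-\xi^2$, $y=1-\eta^2$. Notice that $x,y\ge4A^2$. The constraint gives $(w^2+4A^2)(n^2+4A^2)=4A^2r^2$, and hence
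\[
z=r\xi\eta,\qquad w=r\xi\sqrt y,\qquad n=r\eta\sqrt x,\qquad 2A=r\sqrt{xy}.
\]
Differentiating $w/A=2\xi/\sqrt x$, $n/A=2\eta/\sqrt y$ and $A$, we obtain the unconstrained polynomial system
\begin{equation}\label{eq:new}
\begin{cases}
v'=(q-2)v+3T-\frac32r^2y,\\
r'=(q-2+2x+2vy)r,\\
\xi'=-x(2\xi+4r\eta),\\
\eta'=y(3r\xi-2v\eta),\\
\Omega'=2(q-2+\rho)\Omega,
\end{cases}
\end{equation}
where $T=1-\frac43v^2-r^2-\Omega$ and $2-q=2r^2x+\rho\Omega$. The cofactors that we need are
\begin{equation}\label{eq:cof}
\begin{gathered}
k_A=q+2v+z,\qquad k_T=2(q-2)-8v,\qquad k_\Omega=2(q-2+\rho),\\
k_x=4\xi^2+8z,\qquad k_y=4v\eta^2-6z .
\end{gathered}
\end{equation}

\begin{lemma}\label{le:om}
If $\gamma<10/9$, then $\Omega\to0$ exponentially along every exceptional solution.
\end{lemma}

\begin{proof}
Assume $\Omega>0$ and let $J=\Omega^3\sqrt x/(A^4T)$. By \eqref{eq:cof}, $J'/J=10-9\gamma+2\xi^2$, so $J\to0$ exponentially. Since $\sqrt x\ge2A$, we have $\Omega^3\le J$.
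\end{proof}

\subsection{A monotone function}
Set
\[
t=\eta^2,\qquad p=r\xi,\qquad B=\frac{27+12v}{23},\qquad M=\frac{9+27v}{23},
\]
and define
\[
g=\tfrac{23}{27}B+\tfrac{17}{48}z-\tfrac12tM,\qquad V=\frac{A^{18/23}\,T^{5/46}\,y^{18/115}}{g}.
\]
Thus $1/V$ has the form considered in \eqref{eq:met}. We have
\[
g=1-\tfrac9{46}t+\big(\tfrac49-\tfrac{27}{46}t\big)v+\tfrac{17}{48}z,
\]
with $|v|\le\sqrt3/2$ and $|z|\le1$, so $1/20<g<2$.

\begin{prop}\label{pr:V}
There is $c>0$ such that, along every exceptional solution,
\[
g\,V'/V\ge c\,(M^2+p^2+\eta^2)-2\Omega .
\]
\end{prop}

\begin{proof}
Write $Df=f'-(q-2)f$ and $\delta=(\rho-\frac43)\Omega$. We have $v=M-B/3$ and $r^2+T+\Omega=\frac{23}{27}(B^2-\frac43M^2)$. From \eqref{eq:vz} and \eqref{eq:new},
\begin{align*}
\tfrac{23}{27}DB&=\tfrac{92}{81}\big(B^2-\tfrac43M^2\big)-2p^2+\tfrac23r^2t+\delta,\\
DM&=\tfrac49\big(B^2-\tfrac43M^2\big)-\tfrac32r^2+\tfrac{81}{46}r^2t-\tfrac{18}{23}p^2+3T+\tfrac9{23}\delta,\\
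Dz&=3p^2-4r^2t+p^2t,\qquad t'=(1-t)(6z-4vt).
\end{align*}
By \eqref{eq:cof},
\[
g\frac{V'}V=g\Big(\tfrac43B-\tfrac{18}{115}z+\tfrac{72}{115}vt\Big)-\tfrac{23}{27}DB-\tfrac{17}{48}Dz+\tfrac12t\,DM+\tfrac12Mt'.
\]
Substituting, and using $z=p\eta$ and $Y=B\eta$, we get
\begin{equation}\label{eq:N}
g\frac{V'}V=Q+\tfrac{81}{92}t^2(r^2-p^2)+\tfrac32tT-\big(1-\tfrac9{46}t\big)\delta,
\end{equation}
where
\[
Q=c_1M^2+\eta M(c_2p+c_3Y)+c_4p^2+c_5pY+\tfrac2{45}Y^2
\]
and
\begin{gather*}
c_1=\tfrac{368}{243}-\tfrac{62}{27}t+\tfrac{194}{115}t^2,\qquad c_2=3-\tfrac{27}{10}t,\qquad c_3=\tfrac8{15}-\tfrac{194}{345}t,\\
c_4=\tfrac{15}{16}-\tfrac{4421}{5520}t+\tfrac{81}{92}t^2,\qquad c_5=\tfrac{61}{180}-\tfrac{17}{230}t .
\end{gather*}
Since $p^2\le r^2$, $\delta\le2\Omega$ and $B>0.7$, it suffices to prove that $Q$ is positive definite in $(M,p,Y)$ for every $\eta\in[-1,1]$.

Minimizing the two quadratic polynomials gives $c_1>0.73$ and $c_4>3/4$. Hence, with $\tilde p=p+\frac23c_5Y$,
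\begin{equation}\label{eq:Q}
Q\ge c_1M^2+\eta M(c_2\tilde p+c_6Y)+\tfrac34\tilde p^{\,2}+c_7Y^2,
\end{equation}
where
\[
c_6=c_3-\tfrac23c_2c_5=-\tfrac{13}{90}+\tfrac{1349}{6900}t-\tfrac{153}{1150}t^2,\qquad c_7=\tfrac2{45}-\tfrac13c_5^2 .
\]
The function $c_7$ is concave, and its values at $t=0$ and $t=1$ give $c_7\ge0.006+0.015t$. Moreover $-0.145+0.06t\le c_6\le0$ on $[0,1]$, so
\[
tc_6^2\le0.022t-0.013t^2\le\tfrac45c_7 .
\]
Finally, $\frac13tc_2^2=3t(1-\frac9{10}t)^2\le\frac{40}{81}$ on $[0,1]$. Therefore
\[
\frac{tc_2^2}3+\frac{tc_6^2}{4c_7}\le\frac{40}{81}+\frac15<c_1,
\]
which is the condition for the right-hand side of \eqref{eq:Q} to be positive definite.
\end{proof}

\subsection{A function adapted to the plane waves}
The function $V$ will control the product $AT$. To control $A$ alone we need a second function. Put
\[
s=\Sigma_+,\quad X=1+s,\quad W=X^2-A^2,\quad E=T+\Omega,\quad S=3T+\rho\Omega\le3E .
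\]
From \eqref{eq:hhw},
\begin{equation}\label{eq:W}
X'=(q-2)X+2A^2+S,\qquad W'=2(q-2)W+2XS .
\end{equation}
So $W=0$ is invariant on the boundary $T=\Omega=0$. The function $W$ was used for the non-exceptional models in \cite{HW}.

\begin{lemma}\label{le:W}
At the points of $\mathcal D$ with $A>0$ the following hold.
\begin{enumerate}[(i)]
\item $W\ge\frac23AE$, and $W=0$ only at the plane wave points.
\item $|k_A-W|\le2\sqrt W+2E$.
\item The function $F=X-\sqrt W$ satisfies $A^2/4\le F\le A$ and, along exceptional solutions,
\[
F'/F\ge W-6\sqrt{E/A}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma=\Sigma_-^2+w^2$ and $\nu=n^2+3A^2$. The constraint reads $sA=wn-\sqrt3\,\Sigma_-A$. By the Cauchy--Schwarz inequality and the definition of $\Omega$,
\begin{equation}\label{eq:cs}
s^2A^2\le\sigma\nu,\qquad 2|s|A\le\sigma+\nu=W-2sX-E .
\end{equation}

(i) If $s\ge0$, this gives $W\ge E$ and $W>0$. If $s<0$, it gives
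\[
E\le(X-A)(X+A+2|s|).
\]
Then $X\ge A$ and $W\ge EA/(1+A)\ge\frac23AE$. If $W=0$, then $E=0$, $s=A-1$ and equality holds throughout \eqref{eq:cs}. This forces $\sigma=\nu=|s|A$ and $(w,-\Sigma_-)=-(n,\sqrt3A)$, which are the equations of the plane wave points.

(ii) By \eqref{eq:cs},
\[
k_A=2X-2\nu-2A^2-\rho\Omega=W+(E-\rho\Omega)+(\sigma-\nu).
\]
Here $|E-\rho\Omega|\le2E$. Since $W-4s\le(1-s)^2\le4$,
\[
(\sigma-\nu)^2\le(W-2sX)^2-4s^2A^2=W(W-4s)\le4W .
\]

(iii) The bounds follow from $F=A^2/(X+\sqrt W)$ and $A\le X\le2$. Along an exceptional solution $W>0$, and \eqref{eq:W} gives
\[
F'/F=k_A+2\sqrt W-S/\sqrt W .
\]
By (i) and (ii), this is at least $W-2E-4\sqrt{E/A}$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

Fix a solution as in the statement. By Lemma \ref{le:om}, $\Omega\to0$ exponentially. We prove successively that, unless we are in case (a), (b) or (c), the product $AT$ tends to zero, $A$ tends to zero, and $n$ does not.

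\begin{prop}\label{pr:1}
Either the solution converges to $RT$, or $AT\to0$.
\end{prop}

\begin{proof}
By Proposition \ref{pr:V}, the function $\log V+40\int_{-\infty}^\tau\Omega$ is nondecreasing, so $V$ has a limit. If the limit is zero, then $AT\to0$ because $y\ge4A^2$.

If it is positive, then $A$ and $T$ are bounded away from zero and $M^2+p^2+\eta^2$ is integrable. By (F1), and since $r\ge2A$, we get $v\to-1/3$ and $\xi,\eta\to0$. Again by (F1), $v'\to0$, that is, $3T-\frac56r^2\to0$. As $r^2+T\to23/27$, we conclude that $r^2\to2/3$ and $T\to5/27$. The limit is $RT$.
\end{proof}

\begin{prop}\label{pr:2}
If $AT\to0$, then either the solution converges to a plane wave point, or $A\to0$.
\end{prop}

\begin{proof}
Assume $A\not\to0$. By Lemma \ref{le:W} there are $a\in(0,1)$ and $\tau_j\to-\infty$ such that $F(\tau_j)\ge e^2a$. The constants below do not depend on $j$. At the plane wave points $k_T=6-4A\ge5$. By Lemma \ref{le:W}(i) and compactness,
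\begin{equation}\label{eq:kT}
k_T\ge4-CW\quad\text{on }\mathcal D\cap\{A\ge a\}.
\end{equation}

Let $I_j(\tau)=6\int_{\tau_j}^\tau\sqrt{E/a}$, and suppose that
\begin{equation}\label{eq:boot}
F\ge a\quad\text{and}\quad I_j\le1\qquad\text{on }[\tau_j,\tau].
\end{equation}
Then $A\ge a$ on this interval, and Lemma \ref{le:W}(iii) gives
\[
F(\tau)\ge ea,\qquad \int_{\tau_j}^\tau W\le\log(1/a).
\]
By \eqref{eq:kT}, $T(\tau')\le CT(\tau)e^{-4(\tau-\tau')}$ for $\tau'\in[\tau_j,\tau]$. Since $T(\tau)\le A(\tau)T(\tau)/a$, we obtain
\[
I_j(\tau)\le C\sqrt{A(\tau)T(\tau)}+C\int_{-\infty}^\tau\sqrt\Omega .
\]
There is $\tau_*$, independent of $j$, such that the right-hand side is at most $1/2$ for $\tau\le\tau_*$. For these times both inequalities in \eqref{eq:boot} have been strictly improved. By continuity they hold on all of $[\tau_j,\tau_*]$.

Letting $j\to\infty$, we find that $F\ge a$ on $(-\infty,\tau_*]$ and that $W$ and $\sqrt E$ are integrable there. Hence $W\to0$ by (F1), and $F$ converges by Lemma \ref{le:W}(iii). As $F\le A\le F+\sqrt W$, also $A$ converges to a positive number. So the $\alpha$-limit set consists of plane wave points with a given value of $A$. There are at most two such points, and the $\alpha$-limit set is connected.
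\end{proof}

\begin{prop}\label{pr:3}
If $A\to0$ and $n\to0$, then the solution converges to $K_*$.
\end{prop}

\begin{proof}
Put $b=n^2+4A^2$. Then $b\to0$ and $q\to2$, and
\begin{equation}\label{eq:zs}
\begin{gathered}
z'=3w^2+O(b+\Omega),\qquad s'=3T+O(b+\Omega),\\
(n^2)'=2(q+4z)n^2+24zA^2 .
\end{gathered}
\end{equation}
We first prove convergence to a Kasner point, distinguishing three cases. In them $\varepsilon\in(0,1)$ is a suitable constant.

\smallskip
\noindent{\bf Case 1:} $\liminf z<-1/2$. Take a very negative $\tau_1$ with $z(\tau_1)\le-\frac12-2\varepsilon$. On any interval $[\tau,\tau_1]$ where $z\le-\frac12-\varepsilon$, the constraint gives $0<A\le|n|$, and $(n^2)'\le-8\varepsilon n^2$. Hence $\int_\tau^{\tau_1}b\le5n^2(\tau)/(8\varepsilon)$. This is as small as we wish if $\tau_1$ is sufficiently negative, and then \eqref{eq:zs} gives $z(\tau)<-\frac12-\varepsilon$. By continuity this inequality holds for all $\tau\le\tau_1$, and so $n^2\to\infty$. This case is impossible.

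\smallskip
\noindent{\bf Case 2:} $\limsup z>-1/2$. Take $\tau_j\to-\infty$ with $z(\tau_j)\ge-\frac12+2\varepsilon$. The function $X$ vanishes only at the Kasner point $(v,z)=(-3/4,-1/2)$, so $X\ge\varepsilon_1>0$ on $\{z\ge-\frac12+\varepsilon\}$. In this region, and for very negative times,
\[
(A^2)'\ge2\varepsilon_1A^2,\qquad (n^2)'\ge4\varepsilon n^2-24A^2 .
\]
So $\Psi=n^2+24A^2/\varepsilon_1$ satisfies $\Psi'\ge4\varepsilon b$. As long as the solution stays in the region, $\int_{\tau_j}^\tau b\le\Psi(\tau)/(4\varepsilon)$, and $\Psi\to0$. By \eqref{eq:zs} and continuity, the solution stays there on $[\tau_j,\tau_*]$, with $\tau_*$ independent of $j$. Thus $b$ is integrable. Now \eqref{eq:zs} shows that $z$ and $s$ converge and that $w^2$ and $T$ are integrable. By (F1) the solution converges to a Kasner point.

\smallskip
\noindent{\bf Case 3:} $z\to-1/2$. By (F1), $z'\to0$, so $w\to0$. Then
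\[
v'=3T+o(1),\qquad T=\tfrac34-\tfrac43v^2+o(1).
\]
For very negative times, any given level in $(-3/4,3/4)$ can be crossed by $v$ in only one direction. Hence $v$ converges, $T\to0$ by (F1), and the limit is again a Kasner point.

\smallskip
Let $(v_0,z_0)$ be the limit, so that $\frac43v_0^2+z_0^2=1$. Applying (F2) to $T$ gives $v_0\le0$. If $z_0=0$, the limit is $K_*$. Assume $z_0\ne0$. Then $wn\ne0$ for very negative times, and
\[
\frac{w'}w=q-2+2v-3z-\frac{4n^2}z,\qquad \frac{n'}n=q+4z+\frac{3w^2}z .
\]
By (F2), $-\frac12\le z_0\le\frac23v_0\le0$. So $1=\frac43v_0^2+z_0^2\le4z_0^2\le1$, which forces $(v_0,z_0)=(-3/4,-1/2)$.

At this point $k_T=6$ and $W=0$. Hence $E\to0$ exponentially and $W\to0$. By \eqref{eq:W}, $W'\le12E$, so $W\to0$ exponentially too. By Lemma \ref{le:W}(ii), $A'/A$ is integrable. This contradicts $A\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
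The four cases exclude each other. Assume that (a), (b) and (c) fail. By the three propositions, $A\to0$ and $n\not\to0$. Since $wn=2zA$, the $\alpha$-limit set lies in $\mathcal A$. It contains a point with $n\ne0$, and hence the closure of its orbit, which is of type II. Along this orbit $w=0$ and
\[
z'=-2n^2(z+2),\qquad n'=(2-2n^2+4z)n .
\]
So $z$ decreases strictly from a limit $z_-$ to a limit $z_+$, and $n\to0$ in both time directions. The function $(1-z^2-n^2)/(z+2)^2$ is a first integral, compare \cite[Eq.~(5.4)]{HHW}. Since $(1-z^2)/(z+2)^2$ increases on $[-1,-1/2]$ and decreases on $[-1/2,1]$, we get $z_+<-1/2<z_-$.

The two limit sets of this orbit are compact and invariant, and on them $n=w=0$ and $v'=3T$. A point of either set where $v$ is maximal has $T=0$, so it is a Kasner point. The one with $z=z_+<-1/2$ is not flat. Thus (d) holds.
\end{proof}

\begin{remark}\label{re:gamma}
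The restriction on $\gamma$ was used only in Lemma \ref{le:om}. For any $0<\gamma<2$, the classification holds for all exceptional solutions along which $\Omega\to0$ exponentially.
\end{remark}

\section{Proof of Theorem \ref{th:small}}

This section also contains the proof of Corollary \ref{co:curv}. We use the centre-unstable manifold theorem \cite[Thm.~III.7]{Sh} in the following form. If an equilibrium of a smooth system has an eigenvalue with negative real part, then it has a neighbourhood $U$ such that the points whose whole backward orbit stays in $U$ lie in a $\mathcal C^1$ submanifold of positive codimension.

\begin{proof}[Proof of Theorem \ref{th:small}]
It suffices to show that, in cases (a), (b) and (c), the solution of \eqref{eq:new} converges to an equilibrium at which the vacuum system has an eigenvalue with negative real part. Indeed, we can then cover these equilibria by countably many neighbourhoods $U$, and take the images of the corresponding submanifolds under the flow at integer times.

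The divergence of the vacuum part of \eqref{eq:new} is
\[
2(q-2)+k_x+k_y+k_T .
\]
At $RT$ the three cofactors vanish, so the trace of the Jacobian is $2(q-2)<0$. At a plane wave point $k_x=k_y=0$. Moreover $k_T$ is an eigenvalue, because $T=0$ is a smooth invariant hypersurface through the point. The other eigenvalues add up to $2(q-2)<0$. This settles (a) and (b).

In case (c) we have $r\to0$ and $v\to-\sqrt3/2$. Suppose that $|\xi(\tau_0)|>2\sup_{\tau\le\tau_0}r$ for some $\tau_0$. Then \eqref{eq:new} gives $|\xi|\to1$, and so
\[
\frac{(r^2y)'}{r^2y}=2(q-2)+4x+4v-6z\to-2\sqrt3,
\]
contrary to (F2). Therefore $\xi\to0$. Next, $\eta'=y(\sqrt3\,\eta+o(1))$, so $\eta$ converges to some $\eta_0$, by the argument on levels used in Case~3 above. At the limit, the linearized equations for $r$ and $\xi$ form a closed triangular system in which $\xi'=-2\xi-4\eta_0r$. Hence $-2$ is an eigenvalue.
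\end{proof}

\begin{proof}[Proof of Corollary \ref{co:curv}]
Let $H$ be the Hubble scalar. It satisfies $H'=-(1+q)H$, so $H\to\infty$. The Kretschmann scalar divided by $H^4$ is a polynomial in the variables of \eqref{eq:hhw}. At a Kasner point it is a nonzero multiple of the product of the three Kasner exponents, which vanishes only at the flat points. In cases (c) and (d), the $\alpha$-limit set contains a non-flat Kasner point.
\end{proof}

\section{Proof of Theorem \ref{th:gold}}

In this section $\Omega=0$ and $\phi=(1+\sqrt5)/2$. Let $h>0$ solve $h'=(2-q)h$. We multiply $v,z,w,n,A,\Sigma_2$ by $h$, keeping the same letters, and we use the time $\theta$ given by $d\theta=-d\tau/h$, which increases towards the singularity. System \eqref{eq:vz} becomes
\begin{equation}\label{eq:hom}
\begin{aligned}
\dot h&=-2n^2-8A^2,& \dot A&=-2XA,\\
\dot v&=\tfrac32w^2+6A^2-3T,& \dot T&=8vT,\\
\dot z&=4n^2-3w^2,& \dot n&=-(2h+4z)n-6wA,\\
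&& \dot w&=(3z-2v)w+8nA,
\end{aligned}
\end{equation}
where now $X=h+v+z/2$, and
\[
wn=2zA,\qquad h^2=\tfrac43v^2+z^2+w^2+n^2+4A^2+T .
\]
We are free to rescale $h$ by a constant. Below we always have $h\le1$.

Consider the three triples $(\alpha_i,\beta_i,\kappa_i)$, $i=1,2,3$, given by
\[
\big(h+2z,\ \sqrt3\,n,\ 2\big),\qquad \big(v,\ \tfrac{\sqrt3}2\Sigma_2,\ -4\big),\qquad \big(3z-2v,\ \sqrt{12}\,w,\ -1\big).
\]
Each satisfies
\[
\dot\alpha_i=\kappa_i\beta_i^2+e_i,\qquad \dot\beta_i=(-\kappa_i\alpha_i+\tilde e_i)\beta_i .
\]
By $wn=2zA$, the errors $e_i,\tilde e_i$ are $O(A^2/n^2)$ for $i=1,2$, and $O(A^2/w^2+T)$ for $i=3$. Write $\alpha_i=\varrho_i\tanh\chi_i$ and $|\beta_i|=\varrho_i/\cosh\chi_i$. Then
\begin{equation}\label{eq:rc}
\dot\varrho_i=\frac{\alpha_ie_i+\beta_i^2\tilde e_i}{\varrho_i},\qquad \dot\chi_i=\kappa_i\varrho_i+\frac{e_i-\alpha_i\tilde e_i}{\varrho_i}.
\end{equation}
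With $P=2h+z$ we also have $P^2=\varrho_1^2+4\varrho_2^2+3w^2+12A^2$ and
\begin{equation}\label{eq:aux}
\begin{gathered}
\dot P=O(A^2/n^2),\qquad \dot h,\ \dot X=O(A^2/w^2+T),\\
\frac d{d\theta}\log\big(AT^{1/4}\big)=-P,\qquad \frac d{d\theta}\log\frac{T|w|}A=8X-6h+O(A^2/w^2).
\end{gathered}
\end{equation}
The point of the proof is that the last cofactor, $8X-6h$, vanishes when the golden cycle performs its $w$-transition.

Let $\Pi$ be the section $\alpha_1=0$, $n\ne0$, normalized by $\varrho_1=1$. Up to the symmetry $(w,n)\mapsto(-w,-n)$, the functions
\[
\lambda=4\varrho_2,\qquad d=\chi_2,\qquad L=-\log A
\]
are coordinates on the part of $\Pi$ where $\lambda$ is near $1$ and $L$ is large. In the limit $L\to\infty$ one has $\lambda=u-1/u$, where $u$ is the Kasner parameter. Define
\[
\mathcal B=\big\{|\lambda-1|\le e^{-L/5},\ |d|\le d_*,\ L\ge L_*\big\}\subset\Pi .
\]

\begin{lemma}\label{le:ret}
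There is a real number $c_0$ with the following property. Given $d_*$, if $L_*$ is large enough, then the orbit of each point of $\mathcal B$ returns to $\Pi$ at a point $(\hat\lambda,\hat d,\hat L)$ that depends continuously on it, and
\begin{gather*}
\hat\lambda-1=-\phi^2(\lambda-1)+O(e^{-2L/5}),\\
\hat d=c_0-d+O(Le^{-L/5}),\qquad \hat L=\phi^2L+O(1).
\end{gather*}
The implied constants depend only on $d_*$.
\end{lemma}

\begin{proof}
We follow the orbit on three consecutive intervals of length $O(L)$. On the first and the third we assume provisionally that $A^2/n^2\le e^{-L/2}$, and on the second that $A^2/w^2+T\le e^{-L/2}$. In each case the resulting formulas improve the bound to $O(e^{-2L/3})$, so by continuity the assumption is justified for large $L$. The symbol $\approx$ means equality up to $O(Le^{-L/2})$. We put $\mu=2-\phi^{-1}=1.38\ldots$ and $P_0=\sqrt{1+\lambda^2/4}$.

\smallskip
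\noindent\emph{First interval:} $0\le\theta\le L/3$. By \eqref{eq:rc} and \eqref{eq:aux} we have $\varrho_1\approx1$, $\varrho_2\approx\lambda/4$ and $P\approx P_0$. Moreover
\[
\chi_1=2\theta+O(Le^{-L/5}),\qquad \chi_2=d-\theta+O(Le^{-L/5}).
\]
Hence $\log|n|$ and $\log T$ both equal $-2\theta+O(1)$. Since $P_0-\frac12=\phi^{-1}$ when $\lambda=1$, \eqref{eq:aux} gives
\begin{equation}\label{eq:A}
\log A=-L-\theta/\phi+O(1).
\end{equation}
So $\log(A/|n|)=-L+\mu\theta+O(1)\le-L/2$, which improves the provisional bound.

At $\theta=L/3$ we have $\alpha_1\approx1$ and $v\approx-\lambda/4$. Therefore
\begin{gather*}
h\approx\tfrac13(2P_0-1),\qquad z\approx\tfrac13(2-P_0),\qquad 2X\approx P_0-\tfrac\lambda2,\\
\alpha_3\approx\omega:=2-P_0+\tfrac\lambda2,\qquad 8X-6h\approx2(1-\lambda).
\end{gather*}
For $\lambda=1$ we get $z>0$, $2X=\phi^{-1}$ and $\omega=\mu$. As $\chi_1$ is large and positive and $\chi_2$ is large and negative, at this time
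\begin{equation}\label{eq:out}
\log(T/|n|)=2d+\text{const}+O(Le^{-L/5}).
\end{equation}
Here and below, ``const'' stands for absolute constants.

\smallskip
\noindent\emph{Second interval:} $L/3\le\theta\le3L/2$. Now $h$, $X$ and $\varrho_3\approx\omega$ are constant up to $O(Le^{-L/2})$, and \eqref{eq:A} remains valid. The initial value of $|w|=2|z|A/|n|$ and \eqref{eq:rc} give
\[
\chi_3=L-\mu\theta+O(1),\qquad \log|w|=-|L-\mu\theta|+O(1).
\]
By \eqref{eq:aux}, the quantity $\log(T|w|/A)$ varies by $O(Le^{-L/5})$, and by \eqref{eq:out} it is $O(1)$. Thus $\log T$ and $\log(A/|w|)$ both equal
\[
\max\big(-2\theta,\,-2L+2\phi^{-2}\theta\big)+O(1)\le-\tfrac23L+O(1),
\]
which improves the provisional bound.

At $\theta=3L/2$ we have $\alpha_3\approx-\omega$, with the same $h$ and $X$ as before. So $z$ has decreased by $\omega/2$ and $v$ has increased by $\omega/4$, up to the same error. This gives
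\[
-\alpha_1\approx\varrho_1\approx1+\tfrac\lambda2-P_0,\qquad 4v\approx4\varrho_2\approx2-\tfrac\lambda2-P_0 .
\]
For $\lambda=1$ both right-hand sides equal $\phi^{-2}$, and $z<0$. Since $T|w|/A=2|z|T/|n|$, formula \eqref{eq:out} holds at this time too, with another constant. Now $\chi_1$ is large and negative and $\chi_2$ is large and positive, so
\[
\log(T/|n|)=-(\chi_1+2\chi_2)+\text{const}+O(e^{-L/5}).
\]
Therefore, for an absolute constant $c_0$,
\begin{equation}\label{eq:in}
\chi_2+\tfrac12\chi_1=c_0-d+O(Le^{-L/5}).
\end{equation}

\smallskip
\noindent\emph{Third interval:} from $\theta=3L/2$ until $\chi_1=0$ or $\theta=3L$. Again $\varrho_1$, $\varrho_2$ and $P$ are constant up to $O(Le^{-L/2})$. Since $4\varrho_2-\varrho_1=O(e^{-L/5})$, \eqref{eq:rc} shows that \eqref{eq:in} persists and that
\[
\chi_1=-2L+2\phi^{-2}\theta+O(1).
\]
Thus $\log|n|$ and $\log T$ both equal $\chi_1+O(1)$. For $\lambda=1$ we now have $P=\phi^{-2}\sqrt5/2$, so \eqref{eq:aux} gives \eqref{eq:A} once more. Hence $\log(A/|n|)=L-\mu\theta+O(1)\le-L$, which improves the provisional bound.

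It follows that $\chi_1$ has a simple zero at $\theta=\phi^2L+O(1)$, depending continuously on the initial point. This is the return to $\Pi$. The formulas for $\hat d$ and $\hat L$ follow from \eqref{eq:in} and \eqref{eq:A}. Finally,
\[
\hat\lambda\approx f(\lambda)=\frac{2-\lambda/2-P_0}{1+\lambda/2-P_0},
\]
and $f(1)=1$, $f'(1)=-\phi^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gold}]
Take $d_*=|c_0|+2$ and $L_*$ large. We say that a path in $\mathcal B$ is \emph{crossing} if $\lambda-1=e^{-L/5}$ at one of its ends and $\lambda-1=-e^{-L/5}$ at the other. Fix $d_0\in[-1,1]$ and $L_0\ge L_*$, and start with the crossing segment on which $d=d_0$ and $L=L_0$.

By Lemma \ref{le:ret}, $\hat L\ge2L$. Also, the images of the ends of a crossing path satisfy $|\hat\lambda-1|>e^{-\hat L/5}$, with opposite signs of $\hat\lambda-1$. So the image contains a subpath that joins the two sides of $\{|\lambda-1|\le e^{-L/5}\}$ inside this set.

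Along successive returns in $\mathcal B$, the errors in the formula for $\hat d$ add up to less than $1$ if $L_*$ is large. Thus $d$ stays within distance $1$ of $d_0$ and of $c_0-d_0$ alternately, and so $|d|\le d_*$. The subpath is therefore crossing, and we can repeat the construction indefinitely. We obtain nested nonempty compact subsets of the initial segment. Any point of their intersection returns to $\mathcal B$ infinitely often.

At these returns $L\to\infty$, so their times tend to $\tau=-\infty$. The Hubble-normalized value of $\Sigma_2|N_-|$ at each of them is
\[
\frac{\lambda}{6h^2\cosh d}\ge c>0 .
\]
In particular $N_-\not\to0$, while $\liminf A=0$, so the solution is in case (d).

We have found such a point for every $(d_0,L_0)$ in a set with nonempty interior. These points form a subset of $\Pi$ of Hausdorff dimension at least two. As the flow is transversal to $\Pi$ there, their orbits fill a set of dimension at least three.
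\end{proof}

\end{document}
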